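\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{slem}[thm]{Sublemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Bounded spectral gaps and inertial manifolds in the plane]{Convex planar domains with bounded spectral gaps, and reaction-diffusion systems without inertial manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

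\begin{abstract}
If the Laplacian of a domain has arbitrarily large spectral gaps, then every dissipative reaction-diffusion system with equal diffusion rates on it has an inertial manifold. In the plane, Weyl's law does not decide whether such gaps always exist. We show that they do not: there are smooth strictly convex planar domains whose Dirichlet and Neumann eigenvalues have bounded gaps, and they are $C^1$ dense among smooth strictly convex domains. On each of them there is a smooth autonomous system of four equations, with Neumann conditions, whose global attractor lies in no finite-dimensional Lipschitz submanifold. Hence the finite-dimensional Lipschitz reduction of such systems, which always holds in one space dimension, can fail in two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{motivation}

A basic question about a dissipative PDE is whether its long-time dynamics is that of an ODE. An inertial manifold, introduced by Foias, Sell and Temam \cite{FST88}, gives a positive answer. The model problem is
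\[
\partial_t u=\Delta u+f(x,u)\ \text{ in }\Omega,\qquad \partial_n u=0\ \text{ on }\partial\Omega,\qquad u\in\R^m, \tag{$\clubsuit$}
\]
where $\Omega$ is a bounded domain. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta$. We recall what is known.

\textbf{(I)} An inertial manifold exists as soon as some gap $\lambda_{n+1}-\lambda_n$ exceeds twice the Lipschitz constant of the nonlinearity. The factor two is optimal for abstract equations \cite{Mik91,Rom93}. Chen \cite[Section 3]{Che19} derives this condition from exponential dichotomies and extends it to cocycles and to ill-posed equations. To apply it to every nonlinearity in ($\clubsuit$), one needs
\[
\sup_n\,(\lambda_{n+1}-\lambda_n)=\infty. \tag{$\spadesuit$}
\]
This holds on an interval. It fails on a three-dimensional cube, where Mallet-Paret and Sell \cite{MS88} replaced it, for scalar equations, by spatial averaging. That method does not apply to general systems.

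\textbf{(II)} Inertial manifolds need not exist. Normally hyperbolic ones were excluded for some reaction-diffusion equations on cubes of dimension three and four \cite{MSS93,Rom00,Rom16}. Lipschitz ones were excluded for abstract equations with bounded gaps by Eden, Kalantarov and Zelik \cite{EKZ13}, and for one-dimensional systems with gradient terms by Kostianko and Zelik \cite{KZ18}. See \cite{Zel14} for a survey.

\textbf{(III)} Dimension two is the borderline case. Weyl's law gives $\lambda_n\sim 4\pi n/|\Omega|$, so the mean gap is constant and ($\spadesuit$) is a question about fluctuations. It holds for rectangles with rational squared side ratio, by the existence of large gaps between sums of two squares \cite{Ric82,MS88}. It is unknown for general rectangles \cite{KLSZ22}, and Romanov \cite[Section 2]{Rom16} calls the description of the planar domains satisfying it a mystery. Both the Poisson and the random matrix models of eigenvalue statistics predict unbounded gaps. To our knowledge no planar domain violating ($\spadesuit$) has appeared in the literature, nor a planar system ($\clubsuit$) without an inertial manifold. (The opposite question, on small gaps, is studied in \cite{Bou26}.)

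\subsection{overview of the main results}

Smooth means $C^\infty$. We say that a spectrum has \emph{bounded gaps} if ($\spadesuit$) fails.

\begin{thmA}\label{A}
There is a bounded domain $\Omega\subset\R^2$, with smooth boundary of positive curvature, whose Dirichlet and Neumann spectra both have bounded gaps. Every bounded planar domain with smooth boundary of positive curvature is a $C^1$ limit of such domains.
\end{thmA}

Call $f\in C^\infty(\overline\Omega\times\R^m,\R^m)$ \emph{admissible} if $f(x,u)=-u$ for large $|u|$. Then ($\clubsuit$) generates a semiflow in $H=L^2(\Omega,\R^m)$. It has a compact global attractor $\mathcal A$, which is the union of the bounded complete trajectories \cite{Tem97}. A \emph{finite-dimensional Lipschitz submanifold} of $H$ is a subset which, near each of its points, is a Lipschitz graph over an open subset of a finite-dimensional subspace, with values in a closed complement. An inertial manifold is such a submanifold which contains $\mathcal A$, is positively invariant and attracts exponentially.

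\begin{thmA}\label{B}
Let $\Omega$ be a smooth bounded planar domain whose Neumann spectrum has bounded gaps, for instance a domain from Theorem \ref{A}. There is an admissible $f$ with $m=4$ such that the following hold.
\begin{enumerate}[(1)]
\item Two distinct trajectories $u^1,u^2$ in $\mathcal A$ satisfy $e^{ct}\|u^1(t)-u^2(t)\|\to0$ as $t\to\infty$, for every $c$.
\item No finite-dimensional Lipschitz submanifold of $H$ contains $\mathcal A$. In particular, \textup{($\clubsuit$)} has no inertial manifold.
\item No injective Lipschitz map $\mathcal A\to\R^N$ takes trajectories to solutions of an ODE with Lipschitz right-hand side.
\end{enumerate}
With a larger $m$, one can take $f$ independent of $x$.
\end{thmA}

Together with (I), this shows that the gap condition is exactly the right hypothesis on the domain.

\begin{corA}\label{C}
Let $\Omega$ be a smooth bounded planar domain. Every admissible system \textup{($\clubsuit$)} on $\Omega$ has an inertial manifold if and only if the Neumann spectrum satisfies \textup{($\spadesuit$)}. This condition fails for some strictly convex domains.
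\end{corA}

\noindent\textbf{mirrors without twist.}
We control only a small positive proportion of the spectrum, but we make it evenly spaced. It comes from waves trapped between two facing arcs of $\partial\Omega$. The arcs are shaped so that the billiard map near the two-periodic orbit is conjugate to a rotation by a badly approximable angle $\alpha$. The trapped waves then have frequencies
\[
k=2\pi j+\alpha(n+\tfrac12)+c+O(k^{-1}),
\]
where $n$ runs over an interval of length comparable to $k$. These numbers are $O(k^{-1})$-dense, so their squares are $O(1)$-dense.

Such billiards were proposed by Treschev \cite{Tre13}, who found them as formal power series; Gevrey properties of the series are studied in \cite{WZ22,Kov24}. We need an actual smooth table, so we construct one as a tool. The reduction of the linearized equation adapts Levi and Moser \cite{LM01} and Wang and Zhang \cite{WZ22}. The equation for the change of the mirror is solved as an Abel equation, within a Nash--Moser scheme in the spirit of the constructions of Zoll structures in \cite{Gui76,AMN21}. Quasimodes on invariant curves go back to Keller and Rubinow \cite{KR60}; see also \cite{Laz93}. That linear quantization rules have exceptional statistics was pointed out by Berry and Tabor \cite{BT77}.

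\medskip
\noindent\textbf{loss of the inertial manifold.}
Bounded gaps allow two components to pass a solution back and forth, moving it to the next eigenvalue each time. This mechanism comes from \cite{Mes91,EKZ13,KZ18}. Here it has to be realized by a smooth pointwise nonlinearity, with no explicit knowledge of the eigenfunctions.

\subsection{structure of the paper}

Section \ref{mirror} constructs the mirrors, Section \ref{gaps} proves Theorem \ref{A}, and Section \ref{manifolds} proves Theorem \ref{B} and Corollary \ref{C}. The two standard tools that we quote, Hamilton's implicit function theorem and the symbol calculus of oscillatory functions, are stated in the appendices.

\medskip
\noindent\textbf{Guide to Notation:}
\begin{itemize}
\item $\alpha=\pi(3-\sqrt5)$ and $\omega=e^{i\alpha}$. We use only that $0<\alpha<\pi$ and that, for some $c_0>0$,
\begin{equation}\label{dioph}
|n\alpha/2\pi-j|\ge c_0/n\qquad\text{for all integers } n\ge1 \text{ and } j.
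\end{equation}
\item $\D$: the closed unit disc, with variable $z=z_1+iz_2=re^{i\theta}$. Even and odd refer to $z\mapsto-z$.
\item $\phi^\pm(z)=\phi(\omega^{\pm1}z)$, \ $\Pi_n\phi(z)=\frac1{2\pi}\int_0^{2\pi}e^{-int}\phi(e^{it}z)\dd t$, \ $\av\phi=\Pi_0\phi$.
\item $\|\cdot\|_n$: the $C^n$ norm. $\|\cdot\|$ and $(\cdot,\cdot)$: the $L^2$ norm and inner product.
\item $L_1,L_2,L_{12},\dots$: partial derivatives of a function $L$ of two variables.
\end{itemize}

\section{Mirrors whose billiard map is a rotation}\label{mirror}

\subsection{statement and preliminaries}

For a function $L(s,t)$ and a real function $X$ on a disc centered at $0$, put
\[
\mathcal E_L(X)=L_2(X^-,X)+L_1(X,X^+).
\]
The average $\av\cdot$ is rotation invariant, and $\partial_\theta$ and $r\partial_r$ commute with rotations. Hence, for all $L$ and $X$,
\begin{equation}\label{noether}
\av{\mathcal E_L(X)\,\partial_\theta X}=0,\qquad
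\av{\mathcal E_L(X)\,r\partial_rX}=r\partial_r\av{L(X,X^+)}.
\end{equation}
A chord between the mirrors $y=\pm h(x)$, with endpoints over $s$ and $t$, has length
\[
\Lambda(s,t)=\sqrt{(s-t)^2+(h(s)+h(t))^2}.
\]
The equation $\mathcal E_\Lambda(X)=0$ says that, for each $z$, the numbers $X(\omega^nz)$ are the abscissas of the successive reflections of a billiard orbit.

\begin{prop}\label{prop:mirror}
There are a smooth even function $h$ near $0\in\R$, with $h(0)=\frac12$ and $h''(0)<0$, and a smooth function $X(z)=\re z+O(|z|^3)$ near $0\in\mathbb C$, such that $\mathcal E_\Lambda(X)=0$.
\end{prop}

We use the terminology of Appendix \ref{app:tame} and three tame spaces of real functions: the odd functions $\mathcal O\subset C^\infty(\D)$, the radial functions $\mathcal R\subset C^\infty(\D)$, and the even functions $\mathcal U\subset C^\infty([-2,2])$. Put $X_0=\re z$.

Integration by parts gives $\|\Pi_n\phi\|_j\le C_j(1+|n|)^{-3}\|\phi\|_{j+3}$. So, by \eqref{dioph}, the operators
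\begin{equation}\label{cohom}
\mathcal K_l\phi=\sum_{n\ne l}\frac{\Pi_n\phi}{\omega^{n-l}-1},\qquad l=0,1,
\end{equation}
are tame, and $\zeta=\mathcal K_l\phi$ solves $\omega^{-l}\zeta^+-\zeta=\phi-\Pi_l\phi$. On the functions $\phi\in\mathcal R$ with $\phi(0)=0$, the operators
\begin{equation}\label{divide}
\frac{\phi}{|z|^2}=\int_0^1t\log\frac1t\,(\Delta\phi)(tz)\dd t,\qquad
(r\partial_r)^{-1}\phi=\int_0^1\phi(tz)\frac{\mathrm dt}t
\end{equation}
are tame as well.

\subsection{a weighted Abel equation}

\begin{lem}\label{lem:abel}
For $X\in\mathcal O$ near $X_0$ and even $\mu\in C^\infty(\D)$ near $1$, there is a smooth tame map $(X,\mu,\phi)\mapsto\psi\in\mathcal U$, linear in $\phi\in\mathcal R$, such that $\av{\mu\,\psi(X)}=\phi$.
\end{lem}

\begin{proof}
We first treat $X=X_0$ and then reduce the general case to it.

\begin{slem}\label{slem:abel}
The assertion holds for $X=X_0$, with $\psi$ defined on $[-1,1]$.
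\end{slem}

\begin{proof}
Regard $\phi$ as an even function of $r\in[-1,1]$ and set
\[
\mathcal B\phi(s)=\frac{\mathrm d}{\mathrm ds}\Big(s\int_0^{\pi/2}\phi(s\sin\vartheta)\sin\vartheta\dd\vartheta\Big)
=\frac{\mathrm d}{\mathrm ds}\int_0^s\frac{r\phi(r)\dd r}{\sqrt{s^2-r^2}},
\]
the last form being for $s>0$. The operator $\mathcal B$ is tame and preserves evenness. It is injective by Abel's inversion formula. If $\psi$ is even and $\phi=\av{\mu\,\psi(z_1)}$, the last integral equals
\[
\frac1{2\pi}\int_{|z|<s}\frac{\mu(z)\psi(z_1)}{\sqrt{s^2-|z|^2}}\dd z_1\mathrm dz_2
=\int_0^s\psi(t)\,\frac1\pi\int_{-\pi/2}^{\pi/2}\mu\big(t,\sqrt{s^2-t^2}\sin\vartheta\big)\dd\vartheta\dd t .
\]
Differentiate in $s$, integrate by parts in $\vartheta$, and put $t=\tau s$. This gives $\mathcal B\av{\mu\,\psi(z_1)}=\mathcal T\psi$, where
\[
\mathcal T\psi(s)=\mu(s,0)\psi(s)+\frac{s^2}\pi\int_0^1\!\int_{-\pi/2}^{\pi/2}\mu_{22}\big(\tau s,s\sqrt{1-\tau^2}\sin\vartheta\big)\cos^2\vartheta\;\psi(\tau s)\dd\vartheta\dd\tau .
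\]
Write $\mathcal T=\mathrm{id}+\mathcal N$. The operator $\mathcal N$ is bilinear in $(\mu-1,\psi)$, and Leibniz's rule gives
\[
\|(\mathcal N\psi)^{(n)}\|_0\le C\|\mu-1\|_2\|\psi^{(n)}\|_0+C_n\sum_{j<n}\|\mu-1\|_{n-j+2}\|\psi\|_j ,
\]
with $C$ independent of $n$. Assume $C\|\mu-1\|_2\le\frac12$. By induction on $n$, the Neumann series for $\mathcal T^{-1}$ converges in every $C^n$. Induction and the interpolation inequalities also give
\[
\|\mathcal T^{-1}g\|_n\le C_n\big(\|g\|_n+\|\mu\|_{n+2}\|g\|_0\big).
\]
The family $\mathcal T^{-1}$ is therefore tame. It is continuous by the resolvent identity, and so it is smooth tame by Appendix \ref{app:tame}(c). Take $\psi=\mathcal T^{-1}\mathcal B\phi$ and use the injectivity of $\mathcal B$.
\end{proof}

Extend $X-X_0$, by a fixed tame linear operator, to an odd function supported in $|z|<2$. Then $(s,t)=(X(z),z_2)$ are global coordinates on the plane. In these coordinates $|z|^2=N(s,t)$, where $N$ is even and close to $s^2+t^2$.

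Let $t_0(s)$ be the unique zero of $N_2(s,\cdot)$; it is obtained by inverting the map $(s,t)\mapsto(s,\frac12N_2)$. Put $J(s)=N(s,t_0(s))$. The function $t_0$ is odd, $J$ is even and $J(0)=0$. Taylor's formula gives $N=\beta(s)^2+\tilde\beta(s,t)^2$, where
\[
\beta=s\Big(\int_0^1(1-\tau)J''(\tau s)\dd\tau\Big)^{1/2},\qquad
\tilde\beta=(t-t_0)\Big(\int_0^1(1-\tau)N_{22}\big(s,t_0+\tau(t-t_0)\big)\dd\tau\Big)^{1/2}.
\]
The map $\Psi(z)=\beta(X(z))+i\tilde\beta(X(z),z_2)$ is odd, is close to the identity, and satisfies $|\Psi(z)|=|z|$. So it is a diffeomorphism of $\D$. We cut it off to the identity outside a neighborhood of $\D$. All these objects, and $\Psi^{-1}$, are smooth tame functions of $X$ by Appendix \ref{app:tame}(b).

Put $\tilde\mu=(\mu/\det D\Psi)\circ\Psi^{-1}$, which is even and close to $1$. Integrating against radial test functions and changing variables by $\Psi$, we find
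\[
\av{\mu\cdot(\tilde\psi\circ\beta)(X)}=\av{\tilde\mu\,\tilde\psi(z_1)}
\]
for every $\tilde\psi$. Let $\tilde\psi$ be the solution of $\av{\tilde\mu\,\tilde\psi(z_1)}=\phi$ given by Sublemma \ref{slem:abel}. Extend it to an even function on $\R$ by a fixed tame linear operator, and set $\psi=\tilde\psi\circ\beta$.
\end{proof}

\subsection{an approximate right inverse}

We look for $h$ in the form $h(\epsilon s)=\frac12(1-\epsilon^2U(s))$ with $U\in\mathcal U$. Then $\Lambda(\epsilon s,\epsilon t)=1+\epsilon^2L(s,t)$, where
\[
L(s,t)=\ell\Big(\epsilon,\,s-t,\,\frac{U(s)+U(t)}2\Big),\qquad
\ell(\epsilon,d,v)=\frac{d^2-2v+\epsilon^2v^2}{1+\sqrt{\epsilon^2d^2+(1-\epsilon^2v)^2}} .
\]
The function $\ell$ is smooth across $\epsilon=0$, and $\ell(0,d,v)=\frac12d^2-v$. Write $E=\mathcal E_L(X)$. We add a counterterm $\rho\in\mathcal R$ and define
\[
\mathcal F(\epsilon;X,U,\rho)=E+\rho\,\partial_\theta X\in\mathcal O .
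\]
For $\epsilon=0$ we have $E=2X-X^+-X^--U'(X)$. Hence $\mathcal F$ vanishes at $(0;X_0,U_0,0)$, where $U_0(s)=(1-\cos\alpha)s^2$. It is smooth tame in a neighborhood of this point, and we work in such a neighborhood, shrinking it when needed.

For $g\in\mathcal O$ put
\[
\sigma[g]=\frac{\av{g\,\partial_\theta X}}{\av{(\partial_\theta X)^2}}\in\mathcal R .
\]
The numerator and the denominator vanish at $0$. After division by $|z|^2$, the denominator is close to $\frac12$. So $\sigma[g]$ is smooth tame in $(X,g)$ by \eqref{divide}. The first identity in \eqref{noether} gives
\begin{equation}\label{counter}
\rho=\sigma[\mathcal F],\qquad E=\mathcal F-\sigma[\mathcal F]\,\partial_\theta X .
\end{equation}

\begin{lem}[A key lemma]\label{lem:inverse}
There are maps $\mathcal Vg\in\mathcal O\times\mathcal U\times\mathcal R$, linear in $g\in\mathcal O$, and $Q\{e,g\}\in\mathcal O$, bilinear in $e,g\in\mathcal O$, both smooth tame jointly in these arguments and in $(\epsilon,X,U,\rho)$, such that
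\[
D_{(X,U,\rho)}\mathcal F\cdot\mathcal Vg=g+Q\{\mathcal F,g\}.
\]
\end{lem}

\begin{proof}
The derivative of $\mathcal F$ in the direction $(w,\psi,\sigma)$ is
\begin{equation}\label{derivative}
\mathcal Jw+\rho\,\partial_\theta w+\mathcal E_{\dot L}(X)+\sigma\,\partial_\theta X .
\end{equation}
Here $\dot L(s,t)=\frac12\ell_v\cdot(\psi(s)+\psi(t))$, and
\[
\mathcal Jw=a^-w^-+bw+aw^+,\qquad a=L_{12}(X,X^+),\quad b=L_{22}(X^-,X)+L_{11}(X,X^+).
\]

\textbf{(I)} \emph{Choice of $\sigma$ and $\psi$.} Take $\sigma=\sigma[g]$. Let $c$ be the value of $\ell_v$ along $(s,t)=(X,X^+)$, and put $\mu=-\frac12(c+c^-)$. This function is even and close to $1$, and
\[
\av{\dot L(X,X^+)}=-\av{\mu\,\psi(X)}.
\]
By Lemma \ref{lem:abel} and \eqref{divide}, we can choose $\psi$ with
\[
\av{\mu\,\psi(X)}=-(r\partial_r)^{-1}\av{(g-\sigma\partial_\theta X)\,r\partial_rX}.
\]
Put $g_1=g-\sigma\partial_\theta X-\mathcal E_{\dot L}(X)$. Applying \eqref{noether} to $\dot L$, we get $\av{g_1\partial_\theta X}=\av{g_1r\partial_rX}=0$. Let $Z=\partial_zX$. Since $2\bar z\bar Z=r\partial_rX+i\partial_\theta X$, we have $\av{\bar z\bar Zg_1}=0$, that is,
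\begin{equation}\label{solvable}
\Pi_1(\bar Zg_1)=0 .
\end{equation}

\textbf{(II)} \emph{The Wronskian.} Differentiation of $E$ gives
\begin{equation}\label{jacobi}
\partial_zE=\bar\omega a^-Z^-+bZ+\omega aZ^+ .
\end{equation}
Put $W=2a\im(\omega Z^+\bar Z)$. At the base point, $W=-\frac12\sin\alpha\ne0$. By \eqref{jacobi}, $W-W^-=2\im(\bar Z\partial_zE)$. Hence
\begin{equation}\label{wronski}
W-\av W=2\,\mathcal K_0\big[\big(\im(\bar Z\partial_zE)\big)^+\big].
\end{equation}

\textbf{(III)} \emph{Choice of $w$.} Put
\[
g_2=g_1/\av W,\qquad \zeta=\mathcal K_1(-i\bar Zg_2),\qquad w=2\re(Z\zeta).
\]
The functions $g_2,\zeta,w$ are odd. Since $\av W$ is radial, \eqref{solvable} shows that
\[
\delta:=\bar\omega\zeta^+-\zeta=-i\bar Zg_2 .
\]
Substitute $\zeta^+=\omega(\zeta+\delta)$ and $\zeta^-=\bar\omega\zeta-\delta^-$ into $\mathcal J(Z\zeta)$ and use \eqref{jacobi}:
\[
\mathcal J(Z\zeta)=\zeta\,\partial_zE+\omega aZ^+\delta-a^-Z^-\delta^- .
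\]
The last term is purely imaginary. Therefore $\mathcal Jw=Wg_2+2\re(\zeta\,\partial_zE)$.

Define $\mathcal Vg=(w,\psi,\sigma)$. Each of the above steps is smooth tame and linear in $g$. With this choice, \eqref{derivative} equals
\[
g+(W-\av W)g_2+2\re(\zeta\,\partial_zE)+\rho\,\partial_\theta w .
\]
Substitute \eqref{wronski} and then \eqref{counter} in the last three terms. They become a smooth tame expression, bilinear in $(\mathcal F,g)$, which defines $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mirror}]
By Lemma \ref{lem:inverse} and Theorem \ref{thm:hamilton}, for small $\epsilon>0$ there is a solution $(X,U,\rho)$ of $\mathcal F=0$ close to $(X_0,U_0,0)$. By \eqref{counter}, $\rho=0$ and $E=0$. So the corresponding $h$ satisfies $\mathcal E_\Lambda(\epsilon X)=0$ and $h''(0)=-\frac12U''(0)<0$. A homothety of the $(x,y)$-plane makes $h(0)=\frac12$. The function $X$ is odd with nonzero differential at $0$, so a rotation and a dilation of $z$ give the stated normalization.
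\end{proof}

\section{Relation between rigid rotation and bounded gaps}\label{gaps}

Let $h$ and $X$ be as in Proposition \ref{prop:mirror}. In this section $(x,y)$ is a point of the plane, and $\Omega$ is a smooth bounded domain such that, for some $\delta>0$,
\begin{equation}\label{cavity}
\Omega\cap\{|x|<\delta\}=\{|x|<\delta,\ |y|<h(x)\}.
\end{equation}
The rest of $\Omega$ plays no role.

\subsection{the invariant curves and their actions}

Put $\eta(p)=\sqrt{1-p^2}$ and $\varphi_\pm(x,p)=xp\pm h(x)\eta(p)$. Decrease $\delta$ so that, for $|x|,|p|\le\delta$, we have $\frac14<h\le\frac12$ and $\partial_x\partial_p\varphi_\pm>0$. These functions generate canonical transformations
\[
\kappa_\pm:(q,p)=(\partial_p\varphi_\pm,\,p)\longmapsto(x,\xi)=(x,\,\partial_x\varphi_\pm).
\]
They follow a ray from the point $(q,0)$, with horizontal momentum $p$, forward or backward to a mirror. Since $(\eta\mp h'p)^2+(p\pm h'\eta)^2=1+h'^2$, we have
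\begin{equation}\label{normal}
\eta\,\partial_x\partial_p\varphi_\pm=\eta\mp h'p=\nu(x,\xi),\qquad \nu(x,\xi):=\sqrt{1+h'(x)^2-\xi^2}.
\end{equation}

Define the following functions of small $z$:
\[
l=\Lambda(X,X^+),\qquad p=\frac{X^+-X}l,\qquad
q=X+\frac{h(X)p}{\eta(p)}=X^+-\frac{h(X^+)p}{\eta(p)},\qquad \Xi=-\Lambda_1(X,X^+).
\]
The two formulas for $q$ agree because $l\,\eta(p)=h(X)+h(X^+)$. We have $\Xi=p-h'(X)\eta(p)$. The equation $\mathcal E_\Lambda(X)=0$ gives $\Xi^+=\Lambda_2(X,X^+)=p+h'(X^+)\eta(p)$. Thus
\begin{equation}\label{kappa}
\kappa_-(q,p)=(X,\Xi),\qquad \kappa_+(q,p)=(X^+,\Xi^+).
\end{equation}
Up to $O(r^3)$,
\[
(X,\Xi)=r(\cos\theta,\,-\sin\alpha\sin\theta),\qquad
(q,p)=r\big(\cos\tfrac\alpha2\cos(\theta+\tfrac\alpha2),\,-2\sin\tfrac\alpha2\sin(\theta+\tfrac\alpha2)\big).
\]
So for small $r>0$ the curves $\gamma_r:\theta\mapsto(q,p)$ and $\Gamma_r:\theta\mapsto(X,\Xi)$ are embedded and close to ellipses. They have the same action
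\[
I(r)=\av{p\,\partial_\theta q}=\av{\Xi\,\partial_\theta X}=\tfrac12r^2\sin\alpha+O(r^4).
\]
Fix small $0<r_1<r_2$ such that $I(r_1)<I(r_2)$ and such that $|X|\le\delta/4$ and $|q|+|p|/\eta(p)\le\delta/4$ for $r\le r_2$. From now on $r\in[r_1,r_2]$.

Let $S(\theta)$, $\theta\in\R$, be a primitive of $p\dd q$ along $\gamma_r$. Adding $\varphi_\pm-qp$ to it produces primitives $S_\pm$ of $\xi\dd x$ along $\Gamma_r$. By \eqref{kappa}, they are
\[
S_-(\theta)=S(\theta)-\frac{h(X)}{\eta(p)},\qquad S_+(\theta+\alpha)=S(\theta)+\frac{h(X^+)}{\eta(p)},
\]
where the right-hand sides are evaluated at $\theta$.

\begin{lem}\label{lem:action}
$S_+-S_-=1-\alpha I(r)$.
\end{lem}

\begin{proof}
The difference is independent of $\theta$. Since $S_+(\theta+\alpha)-S_-(\theta)=l$, it equals $l-[S_-(\theta+\alpha)-S_-(\theta)]$. The function $S_-(\theta)-I\theta$ is periodic, so averaging in $\theta$ gives $\av l-\alpha I$. By \eqref{noether}, $\av l$ is independent of $r$, and it equals $1$ at $r=0$.
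\end{proof}

\subsection{quasimodes}

\begin{prop}\label{prop:quasi}
Fix the Dirichlet or the Neumann condition. There are constants $c$, $C$, $k_0$ with the following property. Suppose that $k\ge k_0$ and that, for some integers $j$ and $n$,
\begin{equation}\label{quant}
k=2\pi j+\alpha(n+\tfrac12)+c,\qquad I(r_1)\le\frac{n+\frac12}k\le I(r_2).
\end{equation}
Then $-\Delta$ has an eigenvalue in $[k^2-C,k^2+C]$.
\end{prop}

\begin{proof}
Choose $r\in[r_1,r_2]$ with $kI(r)=n+\frac12$. Then Appendix \ref{app:osc} applies to $\gamma_r$ and $\Gamma_r$, with $\theta=\pi/2$ as base point on both. All estimates below are uniform in $k$ and $r$.

\textbf{(I)} \emph{Exact waves.} Let $\chi\in C_c^\infty(-\delta,\delta)$ be equal to $1$ on $[-\delta/2,\delta/2]$. For $v\in\mathcal I(\gamma_r)$ put
\[
\mathcal Pv(x,y)=\Big(\frac k{2\pi}\Big)^{1/2}\int e^{ik(xp+y\eta(p))}\chi(p)\hat v(p)\dd p .
\]
This solves $(\Delta+k^2)\mathcal Pv=0$ in the plane. A stationary point of the phase satisfies $x=q+yp/\eta(p)$ with $(q,p)\in\gamma_r$. So for $|y|\le1$ and $|x|\ge\delta/2$, the function $\mathcal Pv$ and all its derivatives are $O((k|x|)^{-\infty})$.

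Choose $v$ with symbol $\eta(p)^{-1/2}$, and set $u_\pm(x,y)=\mathcal Pv(x,\pm y)$.

\textbf{(II)} \emph{The boundary condition to leading order.} Let $B$ be the boundary operator on the upper mirror $y=h(x)$: $Bu=u$ in the Dirichlet case, and $Bu=(ik)^{-1}(u_y-h'u_x)$ in the Neumann case. Then $\chi(x)Bu_\pm$ is the image of $v$ under an operator of the form (M3) with phase $\varphi_\pm$. On the relevant curve its amplitude is $1$ in the Dirichlet case and, by \eqref{normal}, $\pm\nu$ in the Neumann case.

By \eqref{kappa}, both $\kappa_+$ and $\kappa_-$ map $\gamma_r$ onto $\Gamma_r$, and they shift $\theta$ by a constant. So $\chi Bu_\pm\in\mathcal I(\Gamma_r)$. By (M3) and \eqref{normal}, its symbol with respect to the primitive $S_\pm$ is
\[
\varsigma_\pm\,\nu^{-1/2}\quad\text{(Dirichlet)},\qquad \pm\varsigma_\pm\,\nu^{1/2}\quad\text{(Neumann)}.
\]
Here $\nu=\nu(X,\Xi)$, and $\varsigma_\pm$ are unimodular constants independent of $k$ and $r$. By Lemma \ref{lem:action}, the symbol of $\chi B(u_++u_-)$ with respect to $S_-$ is
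\[
\big(\varsigma_+e^{ik(1-\alpha I)}+\varsigma_-\big)\nu^{-1/2}\qquad\text{or}\qquad
\big(\varsigma_+e^{ik(1-\alpha I)}-\varsigma_-\big)\nu^{1/2},
\]
respectively. Define $c$ by $\varsigma_+e^{ic}=-\varsigma_-$ in the first case and by $\varsigma_+e^{ic}=\varsigma_-$ in the second. By \eqref{quant}, $k(1-\alpha I)=2\pi j+c$, so the symbol vanishes. By (M1),
\[
\chi B(u_++u_-)=k^{-1}b,\qquad b\in\mathcal I(\Gamma_r).
\]

\textbf{(III)} \emph{Two corrections.} The operator $\chi B\mathcal P$ multiplies symbols by a nowhere vanishing function. By (M1) there is $v_1\in\mathcal I(\gamma_r)$ with $b-\chi B\mathcal Pv_1\in k^{-1}\mathcal I(\Gamma_r)$. Let $\chi_1(y)$ be smooth, equal to $0$ for $y\le\frac18$ and to $1$ for $y\ge\frac14$. In $\Omega\cap\{y\ge0\}$ put
\[
w_1=\chi(x)\big(u_++u_--k^{-1}\chi_1(y)\mathcal Pv_1\big).
\]
Terms containing a derivative of $\chi$ are $O(k^{-\infty})$ by (I). Plancherel's theorem in $x$ shows that the commutator $k^{-1}[\Delta,\chi_1]\mathcal Pv_1$ is $O(1)$ in $L^2$. Hence $\|(\Delta+k^2)w_1\|=O(1)$. Moreover $Bw_1=k^{-2}b_1$, where $b_1$ is supported in $\operatorname{supp}\chi$ and, by (M2), $\|\partial_x^sb_1\|=O(k^s)$ for every $s$.

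In the Dirichlet case take $\psi\in C_c^\infty(\R)$ equal to $1$ near $0$. In the Neumann case take $\psi\in C_c^\infty(\R)$ with $\psi(t)=t$ near $0$. Put, respectively,
\[
w_2=k^{-2}b_1(x)\,\psi\big(k(y-h(x))\big),\qquad
w_2=k^{-2}\frac{i\,b_1(x)}{1+h'(x)^2}\,\psi\big(k(y-h(x))\big).
\]
Then $Bw_2=k^{-2}b_1$ and $\|\Delta w_2\|+k^2\|w_2\|=O(1)$. For large $k$, the function $u=w_1-w_2$ equals $\chi(u_++u_-)$ on $0\le y\le\frac18$. So its even extension in $y$ is smooth on $\overline\Omega$. By \eqref{cavity}, this extension satisfies the boundary condition on all of $\partial\Omega$, and $\|(\Delta+k^2)u\|=O(1)$.

\textbf{(IV)} \emph{A lower bound for the norm.} By Plancherel's theorem,
\[
\int_{-1/8}^{1/8}\int_\R|u_++u_-|^2\dd x\dd y
=4\int|\chi\hat v|^2\int_{-1/8}^{1/8}\cos^2(ky\eta)\dd y\dd p
=\big(\tfrac12+O(k^{-1})\big)\|\chi\hat v\|^2 .
\]
By (M2), $\|\chi\hat v\|^2=\int_0^{2\pi}\eta(p)^{-1}\dd\theta+O(k^{-1})\ge2\pi-O(k^{-1})$. The region $|x|\ge\delta/2$ is negligible by (I), so $\|u\|\ge1$ for large $k$. The spectral theorem gives the result.
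\end{proof}

\subsection{proof of Theorem \ref{A}}

\begin{lem}\label{lem:gaps}
If \eqref{cavity} holds, then the Dirichlet and Neumann spectra of $\Omega$ have bounded gaps.
\end{lem}

\begin{proof}
Let $K$ be large. Consider the integers $n$ for which $(n+\frac12)/K$ lies in the middle half of $[I(r_1),I(r_2)]$. They form a block of $N\ge c_1K$ consecutive integers, where $c_1>0$ is independent of $K$.

By Dirichlet's approximation theorem there are coprime integers $P,Q$ with $1\le Q\le N$ and $|Q\alpha/2\pi-P|<1/N$. By \eqref{dioph}, $Q\ge c_0N$. For $0\le s<Q$ the number $s\alpha/2\pi$ is within $1/N$ of $sP/Q$. So, as $n$ runs through the block, the points $n\alpha/2\pi$ are $(1/Q+1/N)$-dense in $\R/\Z$.

Hence we can choose $n$ in the block and $j\in\Z$ such that $k=2\pi j+\alpha(n+\frac12)+c$ satisfies $|k-K|\le C_1/K$. For large $K$ the inequalities in \eqref{quant} hold, and $|k^2-K^2|\le3C_1$. By Proposition \ref{prop:quasi}, every large number $K^2$ is within $C+3C_1$ of an eigenvalue.
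\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\Omega_0$ have smooth boundary of positive curvature. After a similarity, one of its diameters is the segment $\{0\}\times[-\frac12,\frac12]$. Near the upper endpoint, $\partial\Omega_0$ is a graph $y=h_0(x)$ with $h_0(0)=\frac12$, $h_0'(0)=0$ and $h_0''<0$.

For small $\varepsilon>0$ choose a smooth $\chi$ with values in $[0,1]$, supported in $[-\varepsilon,\varepsilon]$, equal to $1$ near $0$, and satisfying $|x\chi'|+|x^2\chi''|\le\varepsilon$. A slowly varying function of $\log|x|$ will do. Put $h_1=h_0+\chi(h-h_0)$. Since $h-h_0=O(x^2)$,
\[
h_1''=(1-\chi)h_0''+\chi h''+O(\varepsilon)<0,\qquad \|h_1-h_0\|_1=O(\varepsilon).
\]
Replace $h_0$ by $h_1$, and do the same at the lower endpoint. The new domain has smooth boundary of positive curvature and satisfies \eqref{cavity} for some $\delta>0$. Lemma \ref{lem:gaps} completes the proof.
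\end{proof}

\section{Inertial manifolds and bounded gaps}\label{manifolds}

In this section $x$ is a point of a smooth bounded planar domain $\Omega$, and all equations carry the Neumann condition. Let $0=\mu_0<\mu_1<\cdots$ be the distinct eigenvalues of $-\Delta$, and assume that $\mu_{j+1}-\mu_j\le G$ for all $j$. We say that a function has \emph{no modes below} $\mu_j$ if it is orthogonal to the eigenspaces of $\mu_0,\dots,\mu_{j-1}$. Fix an open disc $O$ with $\overline O\subset\Omega$.

\subsection{a non-autonomous linear system}

For $t\ge1$ put
\[
a(t)=(G+1)\int_1^t\cos\log\tau\dd\tau=\frac{G+1}{\sqrt2}\,t\sin\Big(\log t+\frac\pi4\Big)-\frac{G+1}2 .
\]
All derivatives of $a$ of positive order are bounded. Consider the system
\begin{equation}\label{linear}
\partial_tv=\Delta v+\begin{pmatrix}a'(t)&0\\0&-a'(t)\end{pmatrix}v+V(x,t)v,\qquad v=(v_0,v_1),\quad t\ge1 .
\end{equation}

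\begin{prop}\label{prop:relay}
There is a smooth real matrix function $V$ such that the following hold.
\begin{enumerate}[(1)]
\item $V$ vanishes for $x\notin O$ and for $t\le2$. Every derivative of $V$ is $O(t^{-\infty})$, uniformly in $x$.
\item The solution of \eqref{linear} with $v(1)=(1,0)$ satisfies $\|v(t)\|\ne0$ for all $t$. For each $j$, it has no modes below $\mu_j$ for all large $t$.
\item $e^{ct}\|v(t)\|\to0$ as $t\to\infty$, for every $c$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct $V$ on successive intervals $[t_j,t_{j+1}]$, with $t_0=1$. At stage $j$, write $y$ for the component $v_{j\bmod2}$ and $w$ for the other one, and put $s=(-1)^j$. We maintain the following property, with $\mu_{-1}=0$.
\begin{enumerate}
\item[(H$_j$)] The function $y(t_j)$ has no modes below $\mu_j$, and its projection on the eigenspace of $\mu_j$ is nonzero. The function $w(t_j)$ has no modes below $\mu_{j-1}$.
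\end{enumerate}
Clearly (H$_0$) holds. Assume (H$_j$). Constants may now depend on $j$ and on the preceding stages, but not on the time $T$ chosen below.

\textbf{(I)} \emph{Free evolution.} Continue the solution for $t\ge t_j$ with $V=0$. Then
\begin{equation}\label{free}
e^{-sa(t)+\mu_jt}y(t)\to\phi\quad\text{in }C^\infty(\overline\Omega),\qquad
\|w(t)\|\le Ce^{-sa(t)-\mu_{j-1}t},
\end{equation}
where $\phi\ne0$ is an eigenfunction. Take a large $T\ge t_j+1$ with $s\sin(\log T+\frac\pi4)=1$, and put $M=e^{sa(T)-\mu_jT}$. Then
\begin{equation}\label{ratio}
\|w(T)\|\le CMe^{GT-2sa(T)}\le C'Me^{-T}.
\end{equation}

\textbf{(II)} \emph{Resetting the low modes of $w$.} Let $\phi_1,\dots,\phi_N$ be an orthonormal basis of real eigenfunctions for the eigenvalues $\lambda_n\le\mu_{j+1}$, with $\lambda_N=\mu_{j+1}$. Eigenfunctions are real analytic in $\Omega$. So there is a disc $O'\subset O$ on whose closure $\phi$ does not vanish, and the $\phi_n$ are linearly independent on $O'$. Choose $\zeta_n\in C_c^\infty(O')$ with $(\zeta_n,\phi_l)=\delta_{nl}$ for $n,l\le N$.

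In the free evolution, $c_n(t)=(w(t),\phi_n)$ solves $c_n'=-(sa'+\lambda_n)c_n$. Let $\tilde c$ be the solution of this equation for $n=N$ with $\tilde c(T)=Me^{-T}$. Fix $\beta\in C_c^\infty(0,1)$ with integral $1$, and put
\[
F(x,t)=\beta(t-T)\Big(\tilde c(t)\zeta_N(x)-\sum_{n\le N}c_n(t)\zeta_n(x)\Big).
\]
Add the source $F$ to the equation for $w$. With $\tilde\beta(t)=\int_0^{t-T}\beta$, the coefficient $(w,\phi_n)$ becomes
\begin{equation}\label{reset}
(1-\tilde\beta(t))\,c_n(t)+\delta_{nN}\,\tilde\beta(t)\,\tilde c(t),\qquad n\le N .
\end{equation}
At time $t_{j+1}=T+1$, therefore, $w$ has no modes below $\mu_{j+1}$ and $(w,\phi_N)\ne0$. The component $y$ is unchanged. So (H$_{j+1}$) holds, with the two components exchanging roles.

\textbf{(III)} \emph{The source comes from a small potential.} By \eqref{free}, for large $T$ the function $|y|/M$ is bounded away from zero on $O'\times[T,T+1]$, and each derivative of $y/M$ is bounded there uniformly in $T$. By \eqref{ratio}, each derivative of $F/M$ is $O(e^{-T})$.

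On $[t_j,t_{j+1}]$ let $V$ have a single nonzero entry, the one feeding $y$ into the equation for $w$. We take it equal to $F/y$ on $O'\times[T,T+1]$ and to zero elsewhere. This entry is smooth and produces exactly the source $F$. Each of its derivatives is $O(e^{-T})$. Fix $T$ so large that all its derivatives of order at most $j$ are bounded by $(T+1)^{-j}$. This completes stage $j$, and (1) follows.

During stage $j$ we have $y\ne0$. By \eqref{reset}, $v$ has no modes below $\mu_{j-1}$ during this stage. This proves (2). Finally, the energy inequality gives
\[
\frac{\mathrm d}{\mathrm dt}\|v\|\le\big(-\mu_{j-1}+G+1+\sup|V|\big)\|v\|\qquad\text{for }t\ge t_j,
\]
which proves (3).
\end{proof}

\subsection{the autonomous system}

\begin{proof}[Proof of Theorem \ref{B}]
We add two components $p=(R\cos\vartheta,R\sin\vartheta)$, which serve as a clock. Let $b(R)$ be smooth, positive on $(\frac14,3)$, zero elsewhere, and equal to $1$ on $[\frac12,2]$. Define a smooth vector field $f_0(p)$ on $\R^2$ by
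\[
\dot R=-b(R)(R-1)^2,\qquad \dot\vartheta=b(R)(R-1).
\]
It has a complete trajectory $p(t)$, contained in $\{1<R<3\}$, with $R=1+1/t$ and $\vartheta=\log t$ for $t\ge1$.

Put $\widetilde V(x,p)=V(x,1/(R-1))$ for $1<R<2$, and $\widetilde V=0$ otherwise. By Proposition \ref{prop:relay}(1), this function is smooth. Consider the system
\begin{equation}\label{system}
\partial_tp=\Delta p+f_0(p),\qquad
\partial_tv=\Delta v+(G+1)\,b(R)\cos\vartheta\begin{pmatrix}1&0\\0&-1\end{pmatrix}v+\widetilde V(x,p)v .
\end{equation}
The spatially constant function $p(t)$ solves the first equation. Along it, for $t\ge1$, the second equation is \eqref{linear}. Let $v$ be the solution from Proposition \ref{prop:relay}. It continues to $t\le1$ as a spatially constant solution, which is bounded because
\[
\int_{-\infty}^1b(R(t))\dd t=\int_2^3\frac{\mathrm dR}{(R-1)^2}<\infty .
\]
For $t\ge1$, $v$ is bounded in $L^2$, hence in $L^\infty$ by parabolic smoothing.

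Thus $u^1=(p,v)$ and $u^2=(p,0)$ are uniformly bounded complete solutions. Modify the nonlinearity outside a ball of $\R^4$ containing their values, so that it becomes admissible. Both solutions then lie in $\mathcal A$, and (1) follows from Proposition \ref{prop:relay}(3).

To prove (2), suppose that $\mathcal A$ lies in a finite-dimensional Lipschitz submanifold $\mathcal M$. By compactness and (1), there are $\tau_n\to\infty$ such that $u^1(\tau_n)$ and $u^2(\tau_n)$ converge to the same point $u_*\in\mathcal A$. Near $u_*$, $\mathcal M$ is a Lipschitz graph. So there is a bounded projection $P$ of finite rank with
\[
\|u-u'\|\le C\|P(u-u')\|\qquad\text{for }u,u'\in\mathcal M\text{ near }u_* .
\]
The unit vectors $e_n=(0,v(\tau_n))/\|v(\tau_n)\|$ therefore satisfy $\|Pe_n\|\ge1/C$ for large $n$. But $e_n$ tends weakly to zero by Proposition \ref{prop:relay}(2), so $Pe_n\to0$. This is a contradiction.

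Two distinct solutions of a Lipschitz ODE approach each other at most exponentially. Hence (1) implies (3).

It remains to remove the dependence on $x$. Take a disc $O_1$ with $\overline O\subset O_1$ and $\overline{O_1}\subset\Omega$. The eigenfunction expansion of a function in $C_c^\infty(\Omega)$ converges in $C^1(\overline\Omega)$. So there are finite linear combinations $g_0,g_1,g_2$ of eigenfunctions $\phi_1,\dots,\phi_d$ with the following properties:
\begin{itemize}
\item $g_0>\frac23$ on $O$, and $g_0<\frac13$ outside $O_1$;
\item $g=(g_1,g_2)$ is a diffeomorphism of $O_1$ onto its image.
\end{itemize}
Let $\chi$ be smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Define
\[
\widehat V(s_0,s,p)=\chi(s_0)\,\widetilde V\big((g|_{O_1})^{-1}(s),p\big)\quad\text{for }s\in g(O_1),
\]
and $\widehat V=0$ otherwise. This function is smooth, and $\widehat V(g_0(x),g(x),p)=\widetilde V(x,p)$ for all $x\in\Omega$.

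Add the equations $\partial_t\xi_n=\Delta\xi_n+\lambda_n\xi_n$, $n\le d$, which have the stationary solution $\xi_n=\phi_n$. In \eqref{system}, replace $\widetilde V$ by $\widehat V$ evaluated at the corresponding linear combinations of the $\xi_n$. The new nonlinearity is independent of $x$, and the argument above applies to $(p,v,\phi_1,\dots,\phi_d)$ and $(p,0,\phi_1,\dots,\phi_d)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
For admissible $f$, the map $u\mapsto f(\cdot,u)+u$ is bounded and globally Lipschitz on $H$. So ($\spadesuit$) gives an inertial manifold by the classical theorem \cite{FST88,Mik91,Rom93}. The converse is Theorem \ref{B}, and the last assertion is Theorem \ref{A}.
\end{proof}

\begin{rmk}[the Allen--Cahn equation]
Let $\Omega$ be a domain from Theorem \ref{A}, with Neumann gaps at most $G$. By \cite[Corollary 4.2]{Rom16}, the equation $\partial_tu=\varepsilon\Delta u+u-u^3$ on $\Omega$ has no absolutely normally hyperbolic inertial manifold when $\varepsilon<3/G$. That criterion requires bounded gaps, and Theorem \ref{A} makes it applicable in the plane.
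\end{rmk}

\begin{rmk}[Problem I: other equations]
Theorem \ref{A} shows that the gap condition fails for both boundary conditions. Theorem \ref{B} is proved only for systems with the Neumann condition: we use two decoupled components and a spatially constant clock. We do not settle the existence of inertial manifolds on these domains for scalar equations, for Dirichlet systems, or for the Navier--Stokes equations.
\end{rmk}

\begin{rmk}[Problem II: generic domains]
Our domains are special, since the twist vanishes on a whole family of invariant curves. Whether a $C^\infty$ generic planar domain satisfies ($\spadesuit$) is not decided here. By Corollary \ref{C}, this is the same as asking whether all admissible systems on a generic planar domain have inertial manifolds.
\end{rmk}

\appendix

\section{Appendix. background on tame maps}\label{app:tame}

We follow Hamilton \cite{Ham82}. A continuous map $P$ between open subsets of graded Fr\'echet spaces is \emph{tame} if locally $\|P(u)\|_n\le C_n(1+\|u\|_{n+d})$ for all large $n$, with a fixed $d$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. We use the following facts from Part II of \cite{Ham82}.
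\begin{enumerate}[(a)]
\item The smooth functions on a compact manifold with boundary form a tame space, and so does every tame direct summand (Section II.1.3). The spaces $\mathcal O,\mathcal R,\mathcal U$ are such summands, by averaging.
\item Tame linear operators, nonlinear differential operators, composition of functions and inversion of diffeomorphisms of a closed manifold are smooth tame. So is any composite of smooth tame maps (Section II.2). A diffeomorphism of the plane which is the identity outside a fixed compact set is regarded as a diffeomorphism of a torus.
\item If a smooth tame family of linear maps has a continuous tame family of inverses, then the family of inverses is smooth tame (Theorem II.3.1.1).
\end{enumerate}

\begin{thm}[{\cite[Theorem III.3.3.1]{Ham82}}]\label{thm:hamilton}
Let $\mathsf F,\mathsf G,\mathsf H$ be tame spaces, and let $\mathcal F$ be a smooth tame map from an open subset of $\mathsf F\times\mathsf G$ to $\mathsf H$, with $\mathcal F(\epsilon_0,u_0)=0$. Suppose that there are smooth tame maps $\mathcal V(\epsilon,u)g$, linear in $g\in\mathsf H$, and $Q(\epsilon,u)\{e,g\}$, bilinear in $e,g\in\mathsf H$, such that
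\[
D_u\mathcal F(\epsilon,u)\,\mathcal V(\epsilon,u)g=g+Q(\epsilon,u)\{\mathcal F(\epsilon,u),g\}.
\]
Then for every $\epsilon$ near $\epsilon_0$ the equation $\mathcal F(\epsilon,u)=0$ has a solution $u$, which tends to $u_0$ as $\epsilon\to\epsilon_0$.
\end{thm}

\section{Appendix. background on oscillatory functions}\label{app:osc}

We recall the one-dimensional case of Maslov's calculus; see \cite[Section 1]{Dui74}, \cite{MF81} and \cite[Chapter 8]{GS13}. Put
\[
\hat v(p)=\Big(\frac k{2\pi}\Big)^{1/2}\int e^{-ikpq}v(q)\dd q .
\]
Let $\gamma:\theta\mapsto(q(\theta),p(\theta))$ be a smooth embedded $2\pi$-periodic curve in the phase plane. Let $S'=pq'$, so that $S(\theta+2\pi)=S(\theta)+2\pi I$ for a constant $I$. Let $k\to\infty$ through values satisfying the Bohr--Sommerfeld condition $kI\in\Z+\frac12$.

The class $\mathcal I(\gamma)$ consists of the families $v=v_k$ which, up to $O(k^{-\infty})$ in the Schwartz space, are finite sums of integrals
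\[
k^{N/2}\int_{\R^N}e^{ik\Phi(q,\vartheta)}A(q,\vartheta,k)\dd\vartheta .
\]
Here $\Phi$ is a real nondegenerate phase function generating an arc of $\gamma$. The amplitude $A$ has support in a fixed compact set and is bounded in $C^\infty$ uniformly in $k$.

Such a family has a \emph{symbol} $\sigma(\theta)$ with respect to $S$. It is a smooth $2\pi$-periodic function, defined modulo $O(k^{-1})$. It is normalized so that a point with $q'(\theta)\ne0$ contributes the leading term
\[
e^{ikS(\theta)-i\pi\iota(\theta)/2}\,|q'(\theta)|^{-1/2}\,\sigma(\theta)
\]
to the stationary phase expansion of $v$ at $q(\theta)$. The integer $\iota(\theta)$ is the Maslov index of the arc from a base point, at which $q'\ne0$, to $\theta$. It changes by $\pm2$ over a period, which accounts for the condition on $kI$. The following hold.
\begin{enumerate}[(M1)]
\item Every family of periodic functions bounded in $C^\infty$ is the symbol of some $v\in\mathcal I(\gamma)$. If the symbol of $v$ is $O(k^{-1})$, then $v\in k^{-1}\mathcal I(\gamma)$.
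\item We have $\|v\|^2=\int_0^{2\pi}|\sigma|^2\dd\theta+O(k^{-1})$ and $\|\partial^sv\|=O(k^s)$. The functions $v$ and $\hat v$ are $O(k^{-\infty})$ away from the projections of $\gamma$ on the $q$-axis and the $p$-axis, respectively.
\item Let $\varphi(x,p)$ be real, with $\partial_x\partial_p\varphi>0$ on a rectangle. Let $\kappa:(\partial_p\varphi,p)\mapsto(x,\partial_x\varphi)$, and suppose that $\gamma$ lies in the interior of the domain of $\kappa$. For $A$ smooth and compactly supported in the rectangle, the function
\[
\Big(\frac k{2\pi}\Big)^{1/2}\int e^{ik\varphi(x,p)}A(x,p)\hat v(p)\dd p
\]
belongs to $\mathcal I(\kappa\circ\gamma)$. With respect to the primitive $S+\varphi-qp$, its symbol is $\varsigma\,A\,(\partial_x\partial_p\varphi)^{-1/2}\sigma$. The constant $\varsigma$ is a root of unity, independent of $k$, $A$ and $v$.
\end{enumerate}
All estimates are uniform over a compact smooth family of curves. The constant $\varsigma$ is determined by signatures of nondegenerate Hessians. It does not change in a connected family of curves with continuously chosen base points.

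\end{document}
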